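# The computational threshold for sparse recovery from Gaussian measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lasso recovers the support of a $k$-sparse vector in $\mathbb R^p$ from about $2k\log p$ Gaussian measurements, while exhaustive search can succeed with far fewer. We ask how many measurements an efficient method needs. For $k=p^{\alpha+o(1)}$, unit coefficients and noise variance $\sigma^2$, we show in two senses that the answer is $2(k+\sigma^2)\log(p/k)$, including the constant. Unconditionally, polynomials of degree $p^c$ have trivial error below this threshold. For general algorithms, any constant-factor improvement would solve negatively spiked sparse PCA polynomially below its conjectured threshold. At small constant signal-to-noise ratio it would also solve the planted submatrix problem in its conjectured hard phase. We give matching algorithms, including one for exact support recovery.

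## 1. Introduction

### The problem

We observe $X\in\mathbb R^{n\times p}$ and
$$y=X\beta+\sigma w,$$
where $X$ and $w$ have independent $N(0,1)$ entries. The signal is $\beta=\sum_{b=1}^k a_be_{i_b}$. The profile $|a_1|\ge\dots\ge|a_k|>0$ is fixed, and $i_1,\dots,i_k$ are distinct uniformly random indices forming the support $S$. Columns $x_i$ with $i\in S$ are *planted*, and the others are *null*. The signal is *flat* if every $a_b=1$.

Throughout, $k=p^{\alpha+o(1)}$ with $\alpha\in(0,1)$ fixed, and $\varepsilon\in(0,1)$ is fixed. "Whp" means with probability tending to 1. Put
$$L=\log\frac pk,\qquad V_j=\sigma^2+\sum_{b\ge j}a_b^2,\qquad n_j=\frac{2LV_j}{a_j^2},$$
$$n_{\rm alg}=\max_j n_j,\qquad n_{\rm ex}=\frac{2\sigma^2}{a_k^2}\Big(\sqrt{\log p}+\sqrt{\log k}\Big)^2 .$$
For flat signals, $n_{\rm alg}=2(k+\sigma^2)\log(p/k)$.

### Previous results

**Algorithms.** At low noise the Lasso recovers the signed support at $n\sim2k\log p$ (Wainwright [1]; Dossal, Chabanol, Peyré and Fadili [2]). Without noise, basis pursuit succeeds at $n\sim2kL$ [3]. Ndaoud and Tsybakov [4] achieve exact recovery in polynomial time with $O(kL+\sigma^2\log p/a_k^2)$ samples.

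For flat signals, exhaustive search finds almost all of the support with only about $2kL/\log(1+k/\sigma^2)$ samples; see [5, 6] and §5.3. The gap is conjectured to be computational [7, 8].

**Lower bounds for this design.** Gamarnik and Zadik [7] proved an overlap gap property below a small multiple of the Lasso threshold. The sharpest earlier bound is due to Bandeira, El Alaoui, Hopkins, Schramm, Wein and Zadik [8]. For flat signals at high signal-to-noise ratio, polynomials of degree $o(k)$ cannot *detect* the signal when $n\le(R(\alpha)-\varepsilon)kL$, where
$$R(\alpha)=\begin{cases}2(1-\sqrt\alpha)/(1+\sqrt\alpha),&\alpha<1/4,\\ (1-2\alpha)/(1-\alpha),&1/4\le\alpha<1/2,\\ 0,&\alpha\ge1/2.\end{cases}$$
Detection is easy above $R(\alpha)$. This route therefore misses the constant 2 for every $\alpha>0$ and gives nothing when $k\ge\sqrt p$. Arpino and Venkataramanan [9] treat detection at all noise levels, up to constants, for $k=o(\sqrt p)$.

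**Other lower bounds.** Known reductions to sparse regression use ill-conditioned designs [10, 11, 12], or nearly isotropic designs in a regime where the signal is not identifiable [13]. Low-degree estimation bounds were introduced in [14] and made sharp for planted matrix and graph models in [15].

### New results

A *degree-$D$ estimator* is a square-integrable $f(X,y)\in\mathbb R^p$ whose coordinates are polynomials of degree at most $D$ in $X$. Their coefficients may be arbitrary functions of $y$.

**Theorem 1 (unconditional lower bound).** There is $c=c(\alpha,\varepsilon)>0$ such that the following holds for large $p$, every $\sigma\ge0$ and every profile. If $k\le n\le(1-\varepsilon)n_j$, then every estimator of degree at most $p^c$ satisfies
$$\sum_{b\ge j}\big(\mathbb E|f_{i_b}|\big)^2\le p^{-c}\,\mathbb E\|f\|^2,\qquad \mathbb E\|f-\beta\|^2\ge(1-p^{-c})\sum_{b\ge j}a_b^2 .$$

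Thus for flat signals below $n_{\rm alg}$, these estimators do asymptotically no better than $f=0$. In particular, they cannot improve on the $2k\log(p/k)$ measurements of basis pursuit, even without noise.

For general algorithms we use two source problems. In both, the goal is to find a uniformly random $s$-subset $S_0\subset[d]$.

* **Negatively spiked sparse PCA**, $\mathrm{NS}(N,d,s,\sigma)$. We see $N$ independent samples from $N\big(0,\,I-1_{S_0}1_{S_0}^\top/(s+\sigma^2)\big)$. Versions of this problem are studied in [11, 12, 16]. For $\sigma\ge s^{-O(1)}$, known efficient algorithms need at least $\min(s^2,d)$ samples, up to logarithms. *Hypothesis NS* asserts only that, for such $\sigma$ and $d=s^{1+c+o(1)}$ with $c>0$, no polynomial-time algorithm succeeds with probability $0.9$ from $O(s\log d)$ samples.

* **Planted submatrix**, $\mathrm{PS}(d,s,\lambda)$. We see $Y=\frac\lambda s1_{S_0}1_{S_0}^\top+W/\sqrt d$, where $W$ is a GOE matrix with off-diagonal variance 1. *Hypothesis PS* is the standard conjecture that no polynomial-time algorithm succeeds with probability $0.9$ when $\lambda<e^{-1/2}$ is fixed and $d=s^{1+c+o(1)}$ with $0<c<1$. The value $e^{-1/2}>0.6$ is the message-passing threshold [17] and, for a Bernoulli support, the low-degree threshold [15].

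An algorithm *weakly recovers* $S$ if, for some constant $\delta>0$, it outputs with probability at least $\delta$ a $k$-set containing at least $\delta k$ elements of $S$. Algorithms may use real arithmetic and Gaussian sampling.

**Theorem 2 (reductions).** Let the signal be flat, let $p^{-O(1)}\le\sigma^2\le O(k)$, and let $n\le(1-\varepsilon)n_{\rm alg}$. Suppose a polynomial-time algorithm weakly recovers $S$. Then there is $s=(1-o(1))k$ such that, for all $k\le d\le k(p/k)^{\varepsilon/2}$, the following problems can be solved in time $p^{O(1)}$ with probability at least $0.9$:

(a) $\mathrm{NS}(N,d,s,\sigma)$, for some $N=O(k\log p)$;

(b) $\mathrm{PS}(d,s,\lambda)$, provided $\lambda\le0.6$, $\ k/(k+\sigma^2)\le0.57\lambda$, and $d/(k\log p)\to\infty$.

**Theorem 3 (matching bounds).**

(a) Suppose $|a_1|/|a_k|=O(1)$ and $n\ge(1+\varepsilon)n_{\rm alg}$. A polynomial-time algorithm finds $\hat\beta$ with $\|\hat\beta-\beta\|=o(\|\beta\|)$ whp. If also $n\ge(1+\varepsilon)n_{\rm ex}$, it finds the signed support whp.

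(b) For flat signals and $n\ge(1+\varepsilon)n_{\rm alg}$, an estimator of degree $O(\log p)$ has $\mathbb E\|f-\beta\|^2=o(k)$.

(c) For flat signals and $k\le n\le(1-\varepsilon)n_{\rm ex}$, every estimator fails whp to find $S$.

Taking $d=\lfloor k^{1+c}\rfloor$ with $c$ small in Theorem 2 gives the following.

**Corollary.** Assume Hypothesis NS. For flat signals with $p^{-O(1)}\le\sigma^2\le O(k)$, the sharp polynomial-time threshold for weak recovery is $n_{\rm alg}$. For exact support recovery it is
$$\max\Big\{2(k+\sigma^2)\log\frac pk,\ \ 2\sigma^2\big(\sqrt{\log p}+\sqrt{\log k}\big)^2\Big\}.$$
When $k/\sigma^2\le1/2$, the same conclusion follows from Hypothesis PS instead.

**Scope.** The three theorems are unconditional, and the corollary is conditional. We do not obtain a reduction from planted clique. Some lower bound on $\sigma$ is needed in the corollary, because lattice reduction recovers discrete signals at exponentially small noise [18]. The degree $p^c$ in Theorem 1 is smaller than the degree $o(k)$ reached for detection in [8].

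## 2. Conditioning on the response

Let $V=\|\beta\|^2+\sigma^2$. Given $(\beta,y)$, the rows of $X$ are independent Gaussians with means $y_\ell\beta/V$ and covariance $I-\beta\beta^\top/V$. Apply to the samples an orthogonal map, depending only on $y$, that sends $y$ to $Re_1$, where $R=\|y\|$.

**Fact 4.** After this rotation, and given $(\beta,y)$, the rows of $X$ are independent Gaussians with covariance $I-\beta\beta^\top/V$. The first row $z$ has mean $R\beta/V$, and the others have mean zero.

So regression consists of one informative row and $n-1$ negatively spiked samples. Below $n_{\rm alg}$, the first row leaves polynomially many candidates for almost every planted column. The other rows are too few to choose among them efficiently. Both lower bounds make this precise.

## 3. Proof of Theorem 1

### 3.1 A norm comparison lemma

A *block model* has coordinates partitioned into blocks $B_b$ and a hidden vector $v=\sum_b v_b$. The $v_b$ are independent, and $v_b$ is supported on $B_b$. Each block is of one of two kinds:

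* *free*: $|B_b|=r$ and $v_b=a_be_{i_b}$, with $i_b$ uniform in $B_b$ and $|a_b|\le1$;
* *pinned*: $v_b$ is deterministic.

The *pinned energy* is $\sum_{b\text{ pinned}}\|v_b\|^2$. We assume $\|v\|^2\le V$. Given $v$, the matrix $A$ has $n$ independent rows with law $N(0,I-vv^\top/V)$.

**Lemma 5.** Let the pinned energy be at most $U$, and put $q=2(U+D)/V+4/r$. Suppose $q\le1/2$ and $D^2qn/V\le1/600$. Then for every polynomial $h(A)$ of degree at most $D$, every free block $b$ and every $i\in B_b$,
$$\mathbb E\big[1\{i_b=i\}\,h^2\big]\le\frac2r\,\mathbb E h^2. \tag{1}$$

*Proof.* Fix $n,r,V,U,D$. We prove by induction on $t\le D$ that (1) holds for polynomials of degree at most $t$ in every block model with pinned energy at most $U+D-t$. The case $t=0$ is trivial.

Let $t\ge1$, and fix such a model, a free block $b$, and $h$ of degree at most $t$. For $i\in B_b$ and $u\in[0,1]$, let $\mathbb E_{i,u}$ denote expectation in the model where block $b$ is pinned to $ua_be_i$. Its pinned energy is at most $U+D-(t-1)$, so (1) holds there in degree $t-1$.

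*Step 1.* Let $g$ be a vector of polynomials of degree at most $t-1$. Splitting $v$ into its pinned and free parts and using Cauchy–Schwarz gives
$$\langle v,g\rangle^2\le2(U+D)\|g\|^2+2V\sum_{b'\text{ free}}g_{i_{b'}}^2 .$$
The induction hypothesis then gives
$$\mathbb E_{i,u}\langle v,g\rangle^2\le qV\,\mathbb E_{i,u}\|g\|^2. \tag{2}$$

*Step 2.* A polynomial $F$ of degree at most $t$ in standard Gaussians satisfies $\mathbb E\|\nabla F\|^2\le t\,\mathbb EF^2$, by its Hermite expansion. Apply this conditionally on $v$, writing each row of $A$ as $(I-vv^\top/V)^{1/2}$ times a standard Gaussian vector. With $\nabla_\ell$ the gradient in row $\ell$, we obtain
$$\mathbb E_{i,u}\Big[\|\nabla F\|^2-\frac1V\sum_\ell\langle v,\nabla_\ell F\rangle^2\Big]\le t\,\mathbb E_{i,u}F^2 .$$
By (2) and $q\le1/2$, it follows that $\mathbb E_{i,u}\|\nabla F\|^2\le2t\,\mathbb E_{i,u}F^2$.

Put $\psi_i(u)=\mathbb E_{i,u}h^2$. Applying the last bound to $h$ and to its partial derivatives gives
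$$\mathbb E_{i,u}\|\nabla h\|^2\le2t\,\psi_i(u),\qquad \mathbb E_{i,u}\|\nabla^2h\|_F^2\le4t^2\psi_i(u). \tag{3}$$

*Step 3.* The derivative of the row covariance in $u$ is $-a_b(e_iv^\top+ve_i^\top)/V$. The Gaussian interpolation formula holds for polynomials even when the covariance is singular, and it gives
$$\psi_i'(u)=-\frac{2a_b}V\sum_{\ell=1}^n\mathbb E_{i,u}\Big[\partial_{\ell i}h\,\langle v,\nabla_\ell h\rangle+h\,\langle v,\nabla_\ell\partial_{\ell i}h\rangle\Big].$$
By Cauchy–Schwarz, (2) and (3), the sum of the first terms is at most $2t\sqrt{qV}\,\psi_i$ in absolute value. The sum of the second terms is at most $2t\sqrt{nqV}\,\psi_i$. Hence
$$|\psi_i'|\le8D\sqrt{qn/V}\,\psi_i\le\tfrac12(\log2)\,\psi_i .$$

So $\psi_i(1)$ is within a factor $\sqrt2$ of $\psi_i(0)$, which does not depend on $i$. Therefore $\psi_i(1)\le2\psi_{i'}(1)$ for all $i,i'\in B_b$. Averaging over $i'$ gives $\psi_i(1)\le2\mathbb Eh^2$. The left side of (1) equals $\psi_i(1)/r$. ∎

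The lemma also proves the low-degree form of Hypothesis NS. Reveal $s$ disjoint random blocks of size $\lfloor d/s\rfloor$, each containing one element of $S_0$, and take $U=0$.

### 3.2 Regression contains a block model

Rescale so that $|a_j|=1$. Reveal $i_1,\dots,i_{j-1}$ and their columns, and subtract their contribution from $y$ to get $y'$. Apply Fact 4 to the remaining problem, with $V=V_j$ and $\mu=\|y'\|/V$. The hypothesis gives $n/V\le2(1-\varepsilon)L$ and $V\ge k/(2L)$. Set
$$\eta^2=\frac\varepsilon8,\qquad\tau^2=2\Big(1-\frac\varepsilon4\Big)L,\qquad K=\eta^{-1}e^{(1-\varepsilon/8)L},\qquad r=\lceil e^{\varepsilon L/9}\rceil .$$

Let $a=(a_b)_{b\ge j}$. On an enlarged probability space, write the planted entries of the first row as
$$z_{i_b}=\zeta_b+\eta g'_b,\qquad \zeta_b=\mu a_b+\sqrt{1-\eta^2}\,g_b,$$
where $g$ and $g'$ are independent $N(0,I-aa^\top/V)$ vectors.

Let $\varphi$ be the $N(0,1)$ density and $\varphi_b$ the $N(\zeta_b,\eta^2)$ density. If $|\zeta_b|\le\tau$, then
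$$\sup\frac{\varphi_b}{\varphi}=\eta^{-1}\exp\frac{\zeta_b^2}{2(1-\eta^2)}\le K.$$

Assign to each $b\ge j$ a pool of $\lfloor(p-k)/k\rfloor$ null indices. The pools are disjoint and uniformly random. If $|\zeta_b|\le\tau$, mark each index $i$ in pool $b$ independently with probability $\varphi_b(z_i)/(K\varphi(z_i))$. This is rejection sampling: the marks are independent Bernoulli$(1/K)$ variables, and given the marks, the marked entries are independent $N(\zeta_b,\eta^2)$.

If at least $r-1$ indices in pool $b$ are marked, let $B_b$ consist of $i_b$ and $r-1$ random marked indices, and call $b$ free. Otherwise let $B_b=\{i_b\}$ and call $b$ pinned.

Let $\mathcal G$ be generated by $i_1,\dots,i_{j-1}$, $y'$, $\zeta$, the sets $B_b$, and all columns outside these sets. Let $A$ be the rotated matrix restricted to $\bigcup_bB_b$, with each first-row entry $z_i$, $i\in B_b$, replaced by $(z_i-\zeta_b)/\eta$.

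**Given $\mathcal G$, the matrix $A$ follows a block model with $v=\sum_{b\ge j}a_be_{i_b}$.** To see this, condition also on the planted indices, the pools and the marks. The planted entries of the first row of $A$ are $g'$, and its null entries are independent standard Gaussians. The other rows played no part in the construction. So the rows of $A$ are independent $N(0,I-vv^\top/V)$. Moreover, the whole experiment is invariant under permutations of $[p]$, and permutations within blocks preserve the revealed data. Hence, given $\mathcal G$, the $i_b$ are independent and uniform in their blocks.

### 3.3 Conclusion

With probability $1-e^{-\Omega(n)}$ we have $\mu^2\le2(1-\varepsilon/2)L$, and then $\tau-\mu=\Omega(\sqrt L)$. Thus $\mathbb P(|\zeta_b|>\tau)\le p^{-\Omega(1)}$. When $|\zeta_b|\le\tau$, the number of marks is binomial with mean $\Omega(e^{\varepsilon L/8})\gg r$. So there is $\kappa>0$ with $\mathbb P(b\text{ is pinned})\le p^{-2\kappa}$ for every $b\ge j$.

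By Markov's inequality, the event $G$ that the pinned energy is at most $p^{-\kappa}V$ has probability at least $1-p^{-\kappa}$. On $G$, Lemma 5 applies with $D=\lfloor p^c\rfloor$ for small $c$. Indeed $n/V\le2L$, while $V$ and $r$ are at least fixed powers of $p$.

Let $f'$ be $f$ with coordinates $i_1,\dots,i_{j-1}$ removed. Given $\mathcal G$, its coordinates are polynomials of degree at most $D$ in $A$. The event $G_b=G\cap\{b\text{ is free}\}$ belongs to $\mathcal G$, so (1) gives
$$\sum_{b\ge j}\mathbb E[1_{G_b}f_{i_b}^2]\le\frac2r\,\mathbb E\|f'\|^2.$$
By Cauchy–Schwarz,
$$(\mathbb E|f_{i_b}|)^2\le2\,\mathbb E[1_{G_b}f_{i_b}^2]+2\,\mathbb P(G_b^c)\,\mathbb Ef_{i_b}^2 .$$
Summing, and decreasing $c$ if necessary,
$$\sum_{b\ge j}(\mathbb E|f_{i_b}|)^2\le(4/r+4p^{-\kappa})\,\mathbb E\|f'\|^2\le p^{-c}\,\mathbb E\|f'\|^2 .$$
Finally, with $m^2=\mathbb E\|f'\|^2$,
$$\mathbb E\|f-\beta\|^2\ge m^2-2p^{-c/2}m\|a\|+\|a\|^2\ge(1-p^{-c})\|a\|^2. \qquad∎$$

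## 4. Proof of Theorem 2

### 4.1 From negatively spiked PCA to regression

Samples can be discarded, so assume $n=\lfloor(1-\varepsilon)n_{\rm alg}\rfloor$. Put
$$V=k+\sigma^2,\quad \mu=\sqrt{(n-1)/V},\quad \tau=\mu+\tfrac\varepsilon4\sqrt L,\quad k'=\lceil ke^{-\varepsilon^2L/64}\rceil,\quad s=k-k'.$$
Let $\mathcal A$ be the given algorithm, preceded by a Haar rotation of the samples and a random permutation of the columns. For every fixed $S$, it succeeds with probability at least $\delta$ on the rotated instance $(X,Re_1)$ of Fact 4.

The plan is to give every source column a first entry that looks planted. We then hide the resulting false candidates among the null columns by rejection sampling, a device familiar from other average-case reductions [16].

**Step 1: a convenient target law.** In the true model $R/\sqrt V$ has the $\chi_n$ distribution. Its log-density has second derivative at most $-1$, its mode is $\sqrt{n-1}$, and its maximum density tends to $\pi^{-1/2}$. So for large $n$ its density is at most twice that of $N(\sqrt{n-1},1)$.

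Let $Q$ be the law obtained by drawing $R\sim N(V\mu,V)$ and then drawing $X$ as in Fact 4. Under $Q$, the algorithm $\mathcal A$ succeeds with probability at least $\delta/2$. Computing covariances shows that under $Q$, given $S$:

* the first row is $z\sim N(\mu1_S,I)$;
* the other rows are independent $N(0,I-1_S1_S^\top/V)$, independent of $z$;
* given $X$, we have $R\sim N(\langle z,1_S\rangle+\sigma^2\mu,\ \sigma^2)$.

**Step 2: the planted columns.** Let $A\in\mathbb R^{(n-1)\times d}$ hold $n-1$ samples of NS with hidden set $S_0$. Draw $k'$ *new* columns in $\mathbb R^{n-1}$, with independent rows $N(0,I_{k'}-\mathbf 1\mathbf 1^\top/V)$. Let $t$ be their sum multiplied by $-1/(s+\sigma^2)$, and add $t$ to every column of $A$.

Consider an $N(0,I_k-\mathbf 1\mathbf 1^\top/V)$ vector, conditioned on $k'$ coordinates with sum $m$. The other $s$ coordinates have mean $-m\mathbf 1/(s+\sigma^2)$ and covariance $I_s-\mathbf 1\mathbf 1^\top/(s+\sigma^2)$. Hence the columns in $S_0$ together with the new columns have independent rows $N(0,I_k-\mathbf 1\mathbf 1^\top/V)$. These $k$ columns will be the planted ones. Given them, the other $d-s$ columns are independent $N(t,I)$.

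Now add a first row. Give each of the $d$ source columns an independent $N(\mu,1)$ entry conditioned to be at most $\tau$. For the new columns, draw $k$ independent $N(\mu,1)$ values and abort if more than $k'$ exceed $\tau$. Each exceeds $\tau$ with probability at most $e^{-\varepsilon^2L/32}$, so aborting has probability $o(1)$ by Markov's inequality. Otherwise delete the first $s$ values that are at most $\tau$, and assign the remaining $k'$ values to the new columns.

The first entries of the columns in $S_0$ have the same law as the deleted values. The lower parts of the planted columns are exchangeable and independent of the first row. So, up to order, the planted columns are within total variation $o(1)$ of their law under $Q$.

**Step 3: the null columns.** We have $\mathbb E\|t\|^2\le nk'/(s+\sigma^2)^2\le p^{-\Omega(1)}$, so $\|t\|\le p^{-\Omega(1)}$ whp. Condition on the planted columns and on such a $t$. Up to total variation $o(1)$, the other $d-s$ source columns $(z,x)\in\mathbb R\times\mathbb R^{n-1}$ are independent with law
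$$\nu=N(\mu,1)\otimes N(t,I)\ \text{ conditioned on }\{z\le\tau,\ \langle t,x\rangle\le1\}.$$
This is because the second constraint fails with probability at most $\exp(-p^{\Omega(1)})$ per column.

Let $\gamma$ be the standard Gaussian law on $\mathbb R^n$. Since $\mu^2\le2(1-\varepsilon)L$,
$$\frac{d\nu}{d\gamma}\le(1+o(1))\,e^{1+\mu\tau-\mu^2/2}\le K:=3e^{(1-0.6\varepsilon)L}.$$
Draw $p-k$ independent vectors from $\gamma$, and mark each with probability $K^{-1}d\nu/d\gamma$. The marked vectors are independent with law $\nu$. Their number is binomial with mean $\Omega(ke^{0.6\varepsilon L})\gg d$, so whp there are at least $d-s$ of them.

Delete the first $d-s$ marked vectors, and add all $d+k'$ columns from Step 2. The $d-s$ source columns outside $S_0$ take the place of deleted vectors with the same law. After a random permutation, the resulting $n\times p$ matrix and its planted set are within total variation $o(1)$ of $(X,S)$ under $Q$. The construction never uses $S_0$.

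**Step 4: the response.** Only the scalar $R$ is missing, and we guess it. Under $Q$ we have $|R|\le H:=2V\mu$ whp. Let $\pi(X,S)$ be the conditional probability under $Q$ that $|R|\le H$ and $\mathcal A$ succeeds. Then $\mathbb E\pi\ge\delta/2-o(1)$, so $\pi\ge\delta/4$ with probability at least $\delta/4-o(1)$.

The conditional density of $R$ is at most $1/\sigma$. Thus a run of $\mathcal A$ with $R$ uniform in $[-H,H]$ succeeds with conditional probability at least $\pi\sigma/(2H)$. Make $\lceil2pH/\sigma\rceil=p^{O(1)}$ independent runs, and intersect each output with the source columns. With probability at least $\delta/5$, this list contains a set $T$ with
$$|T\cap S_0|\ge\delta k-k'\ge\delta k/2.$$
This holds for every fixed $S_0$. Repeating Steps 2–4 on $O(1/\delta)$ fresh batches raises the probability to $0.99$.

**Step 5: recovering $S_0$.** For a fresh NS sample $\xi$, the variable $\langle\xi,1_T\rangle$ is Gaussian with variance
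$$|T|-|T\cap S_0|^2/(s+\sigma^2).$$
Using $k$ fresh samples, whp we estimate these variances within $o(k)$ for all listed sets simultaneously. Since $s+\sigma^2=O(k)$, we can select a listed $T$ with $|T\cap S_0|\ge\delta k/3$.

The statistic $-\xi_i\langle\xi,1_{T\setminus\{i\}}\rangle$ has mean zero for $i\notin S_0$ and mean $\Omega(1)$ for $i\in S_0$. Its subexponential norm is $O(\sqrt k)$. By Bernstein's inequality, averaging over $O(k\log p)$ fresh samples identifies $S_0$ whp. This proves (a), with success probability $0.99-o(1)$. ∎

### 4.2 From planted submatrix to negatively spiked PCA

A reduction from positively spiked covariance to the spiked Wigner model appears in [19]. We need the opposite direction, with a negative spike.

Let $v=1_{S_0}/\sqrt s$ and $\lambda_0=\lambda/\sqrt2$. Let $W'$ be antisymmetric with independent $N(0,1)$ entries above the diagonal. Then
$$M=\frac{Y+W'/\sqrt d}{\sqrt2}=\lambda_0vv^\top+\frac Z{\sqrt d},$$
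where all entries of $Z$ are independent $N(0,1)$.

Draw a standard Gaussian matrix $G\in\mathbb R^{d\times N}$, with $N$ as in (a). Since $N=o(d)$, whp $G^\top G/d\preceq1.01\,I$. Given $G$, the rows of $ZG/\sqrt d$ are independent $N(0,G^\top G/d)$. Add to $MG$ independent rows with law $N(0,\,1.01I-G^\top G/d)$. Up to total variation $o(1)$, the result is
$$F=\lambda_0vv^\top G+\sqrt{1.01}\,G',$$
with $G'$ standard Gaussian and independent of $(G,v)$.

For $u\ge0$, the columns of $(G-uF)/\sqrt{1+1.01u^2}$ are therefore independent $N(0,I-\theta(u)vv^\top)$, where
$$\theta(u)=\frac{2u\lambda_0-u^2\lambda_0^2}{1+1.01u^2}.$$
We have $\theta(0)=0$, and $\theta(0.8)\ge0.57\lambda$ for $\lambda\le0.6$. Since $s/(s+\sigma^2)\le k/(k+\sigma^2)$, some $u$ gives $\theta(u)=s/(s+\sigma^2)$. This produces an instance of NS with the same hidden set, and (b) follows from (a). ∎

**Remark (a converse).** An assumption like Hypothesis NS cannot be avoided. Take a flat regression instance with $n\ge(1-\varepsilon)n_{\rm alg}$ and $\varepsilon<1/2$, and keep the columns with $z_i>\sqrt{2(1-2\varepsilon)L}$. Whp these comprise $s=(1-o(1))k$ planted columns and at most $k(p/k)^{2\varepsilon}$ null ones. By Fact 4, their other $n-1$ rows form exactly an NS instance, with noise variance $\sigma^2+k-s$. Solving it would recover almost all of $S$.

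## 5. Proof of Theorem 3

Successive decoding with a decreasing residual is a familiar idea (see, for example, [20]). The constant in $n_{\rm ex}$ is that of the Gaussian sequence model [21]. We give direct proofs.

### 5.1 Part (a)

Rescale so that $|a_k|=1$, and let $M=|a_1|=O(1)$. Then $n\ge2kL/M^2$. The Gaussian operator norm bound and a union bound give, whp,
$$\|X_J\|_{\rm op}^2\le Cn\quad\text{for all }|J|\le3k. \tag{4}$$
The hypothesis also gives, with $\varepsilon'=\varepsilon$,
$$\sigma^2+\sum_{i:\,|\beta_i|<\tau}\beta_i^2\le\frac{n\tau^2}{2(1+\varepsilon')L}\quad\text{for all }\tau>1. \tag{5}$$
Indeed, the left side is $V_j$ for the first $j$ with $|a_j|<\tau$.

**Approximate recovery.** Choose $\gamma>0$ with $(1+\gamma)^6<1+\varepsilon'$, and let $\tau_t=M(1+\gamma)^{1-t}$. Let $\eta_t$ be the continuous odd function that is zero on $[0,\tau_{t+1}]$, the identity on $[\tau_t,\infty)$, and affine in between. Starting from $\beta^0=0=\eta_0(\beta)$, iterate
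$$\beta^t=\eta_t\big(\beta^{t-1}+X^\top(y-X\beta^{t-1})/n\big).$$
Stop at the first $t$ with $\tau_t\le1$. This takes $O(1)$ steps, and at that point $\eta_t(\beta)=\beta$.

We show by induction that whp $\beta^t$ is $2k$-sparse and $\|\beta^t-\eta_t(\beta)\|^2=o(k)$. Put $h=\beta-\eta_{t-1}(\beta)$ and $e=\beta^{t-1}-\eta_{t-1}(\beta)$. The argument of $\eta_t$ is $\beta+\xi+\Delta$, where
$$\xi=X^\top(Xh+\sigma w)/n-h,\qquad\Delta=(I-X^\top X/n)e .$$

The vector $h$ does not depend on $(X,w)$, and (5) with $\tau=\tau_{t-1}$ bounds $\sigma^2+\|h\|^2$. For $i\in S$ this gives $\mathbb E\xi_i^2\le2(\sigma^2+\|h\|^2)/n=O(1/L)$. So $\|\xi_S\|^2=o(k)$ whp.

Given $Xh+\sigma w$, the null coordinates of $\xi$ are centered Gaussians. Whp their variance is at most $(1+o(1))\tau_{t-1}^2/(2(1+\varepsilon')L)$. By the choice of $\gamma$, whp
$$\sum_{i\notin S}\xi_i^2\,1\{|\xi_i|>\tau_{t+2}\}=o(k).$$

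The vector $e$ is $3k$-sparse. By (4) and the induction hypothesis, $\|\Delta_J\|^2=o(k)$ uniformly over $|J|\le3k$. In particular, only $o(k)$ coordinates have $|\Delta_i|>\tau_{t+1}-\tau_{t+2}$.

Hence $J=S\cup\operatorname{supp}\beta^t$ has only $o(k)$ elements outside $S$, and $\|(\xi+\Delta)_J\|^2=o(k)$. Since $\eta_t$ is $O(1)$-Lipschitz, the induction is complete.

**Exact recovery.** Split the columns at random into $B$ groups, where $B$ is a large constant. Whp each group has between $k/(2B)$ and $2k/B$ planted columns.

Fix a group $g$. Treat $u=X_g\beta_g+\sigma w$ as noise, with variance $\sigma_g^2=\sigma^2+\|\beta_g\|^2\le\sigma^2+2M^2k/B$. Since $n=\Omega(k\log p)$, taking $B$ large ensures two things. The regression on the other columns satisfies (5) with $\varepsilon'=\varepsilon/2$, and
$$n\ge(1+\varepsilon/2)\,2\sigma_g^2\big(\sqrt{\log p}+\sqrt{\log k}\big)^2. \tag{6}$$

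Run the iteration on the other columns. By (4), its residual $\hat u$ satisfies $\|\hat u-u\|^2=o(nk)=o(\|u\|^2)$ whp.

Condition on $u$ and the columns outside $g$, which together determine $\hat u$. For $i\in g$, the statistic $\langle x_i,\hat u\rangle/\|\hat u\|$ is Gaussian with variance at most 1 and mean
$$\frac{\beta_i\langle u,\hat u\rangle}{\sigma_g^2\|\hat u\|}=(1+o(1))\,\beta_i\frac{\sqrt n}{\sigma_g}.$$
By (6) and a union bound, thresholding at $\pm\sqrt{2\log p}$ finds the signed support in $g$ whp. Repeat for every group. ∎

### 5.2 Parts (b) and (c)

**(b)** Use only $\lceil(1+\varepsilon)n_{\rm alg}\rceil$ samples, and let $V=k+\sigma^2$ and $\mu=\|y\|/V$. Output zero unless $1+\varepsilon/2\le\mu^2/(2L)\le3$, an event that holds whp. Given $y$, the variable $z_i=\langle x_i,y\rangle/\|y\|$ is $N(0,1)$ for null $i$ and $N(\mu,1-1/V)$ for planted $i$.

Choose $\rho<1$ with $\rho^2(1+\varepsilon/2)>1$. Let $\psi=T_\rho1_{(\sqrt{2L},\infty)}$, where $T_\rho$ is the Gaussian noise operator. Then $0\le\psi\le1$. For null $i$,
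$$\mathbb E\psi(z_i)^2\le\mathbb P\big(N(0,1)>\sqrt{2L}\big)=o(k/p).$$
For planted $i$, $\psi(z_i)\to1$ in probability. So the estimator $(\psi(z_i))_i$ has mean squared error $o(k)$.

By hypercontractivity, truncating the Hermite series of $\psi$ at degree $D$ changes it by at most $\rho^{D/2}$ in $L^{1+1/\rho}$. The planted density relative to $N(0,1)$ has $L^m$ norm $p^{O(1)}$ for each fixed $m$. Since $1+1/\rho>2$, Hölder's inequality shows that $D=O(\log p)$ suffices.

**(c)** Since $S$ is uniform, least squares over $k$-sets maximizes the probability of exact recovery. Let $i\in S$ minimize $\langle x_i,w\rangle$, and let $i'\notin S$ maximize it. Exchanging $i$ for $i'$ changes the residual sum of squares by
$$2\sigma\langle w,x_i-x_{i'}\rangle+\|x_i-x_{i'}\|^2=-(2+o(1))\sqrt{n\,n_{\rm ex}}+(2+o(1))n$$
whp. Here we used that the components of the columns orthogonal to $w$ are independent of the choice of $i$ and $i'$. The change is negative, so least squares fails whp. ∎

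### 5.3 The hard instances are statistically solvable

For completeness, we check that the gap is present at every constant value of $k/\sigma^2$, including the range of Theorem 2(b). The argument is standard [5, 6]. Let the signal be flat and $n\ge(1+\varepsilon)2kL/\log(1+k/\sigma^2)$.

Since $n\gg k$, whp $\|X1_I+\sigma w\|^2=(1+o(1))n(|I|+\sigma^2)$ for all $I\subset S$ simultaneously. Consider replacing $I$ by a null set $J$, where $|I|=|J|=\ell\ge\delta k$. The direction of $X1_J$ is uniform and independent of $(X_S,w)$. By the spherical cap bound, the replacement fits at least as well as $S$ with probability at most $(1+\ell/\sigma^2)^{-n/2}e^{o(n)}$.

There are $e^{(1+o(1))\ell L}$ such pairs $(I,J)$, and $\log(1+\ell/\sigma^2)\ge\frac\ell k\log(1+k/\sigma^2)$ by concavity. A union bound shows that least squares finds all but $o(k)$ of $S$ whp. Finally, $\log(1+x)>x/(1+x)$ for $x>0$, so this threshold is a constant factor below $n_{\rm alg}$.
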